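\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theor}{Theorem}[section]
\newtheorem*{theor*}{Theorem}
\newtheorem{conj}[theor]{Conjecture}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theor]{Remark}
\newtheorem{Problem}[theor]{Problem}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Prob{{\mathbb P}}
\def\F{{\mathcal F}}
\def\W{{\mathcal W}}
\def\LL{{\mathcal L}}
\def\one{{\bf 1}}
\def\w{{\bf w}}
\def\s{{\bf s}}
\def\rank{\operatorname{rank}}
\def\diag{\operatorname{diag}}

\title{Spectra and Gram matrices of Bernoulli matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that graphs on $n$ vertices have $2^{(1-o_n(1))\binom n2}$ different spectra, as predicted by the conjecture of Haemers. More precisely, there is a non-random border of $O(n/\sqrt{\ln n})$ rows and columns such that, with probability $1-o_n(1)$, a symmetric Bernoulli matrix can be recovered, up to a permutation, from the spectrum of the bordered matrix. We also show that at most $\exp(O(n^2\ln\ln n/\ln n))$ matrices of order $n$ with bounded integer entries can share a Gram matrix, which is optimal up to the factor $\ln\ln n$. In particular, there are only $2^{o(n^2)}$ Hadamard matrices and only $2^{o(n^2)}$ strongly regular graphs of order $n$.
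\end{abstract}

\tableofcontents

\section{Introduction}

A guiding principle in the study of discrete random matrices is that algebraic coincidences have only evident causes. The best understood instance is singularity. Koml\'os \cite{Kom} proved that a Bernoulli matrix is typically invertible, Kahn--Koml\'os--Szemer\'edi \cite{KKS} obtained an exponential bound, and Tikhomirov \cite{T} found the exponential rate. Litvak--Tikhomirov \cite{LT} showed that a sparse Bernoulli matrix is singular essentially only when it has a zero row or column. Corresponding results for dense matrices are due to Jain--Sah--Sawhney \cite{JSS} and, recently, to Hu--Song--Wu \cite{HSW}. For symmetric matrices we refer to \cite{CJMS,LYY}.

Singularity concerns one coefficient of the characteristic polynomial. For the entire polynomial the same principle takes the following form, where $G(n,1/2)$ is the graph whose adjacency matrix has i.i.d.\ Bernoulli($1/2$) entries above the diagonal.

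\begin{conj}[Haemers \cite{H}, see also \cite{vDH}]\label{c:H}
With probability $1-o_n(1)$, every graph having the same spectrum as $G(n,1/2)$ is isomorphic to it.
\end{conj}

Vu \cite{Vu} made the analogous conjecture for symmetric $\pm1$ matrices. Here the relevant probabilities are exponentially small in $n^2$ rather than in $n$, and much less is known. Koval--Kwan \cite{KK} constructed $e^{cn}$ graphs that are determined by their spectra. The situation is better for the {\it generalized spectrum}, which consists of the spectra of a graph and of its complement \cite{JN,WX}. We shall use the following recent result.

\begin{theor*}[Xiang, \cite{X}]
With probability $1-o_n(1)$, every graph having the same generalized spectrum as $G(n,1/2)$ is isomorphic to it.
\end{theor*}

On the exponential scale, it is natural to expect that no spectrum is shared by more than $2^{o(n^2)}$ graphs. This has two consequences, which lie at opposite extremes.

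The first, which is also a consequence of Conjecture~\ref{c:H}, is that the number of different spectra is $2^{(1/2-o_n(1))n^2}$. Xiang's theorem involves two spectra, so it yields only the square root of this number. We are not aware of a better bound.

The second is that the classical sources of large cospectral families, namely strongly regular graphs, symmetric designs and Hadamard matrices, contain only $2^{o(n^2)}$ objects of order $n$. The best estimate known to us is the following.

\begin{theor*}[Ferber--Jain--Zhao, \cite{FJZ}]
There is a universal constant $c>0$ such that for all large $n$ the number of $n\times n$ Hadamard matrices is at most $2^{(1-c)n^2/2}$.
\end{theor*}

The authors of \cite{FJZ} conjecture the bound $2^{O(n\ln n)}$ and single out $2^{o(n^2)}$ as an open problem.

The purpose of this paper is to prove both consequences. By a {\it border} we mean a graph $H$ with a distinguished set of vertices $U$. Given a graph $G$, let $G*H$ be the disjoint union of $G$ and $H$ together with all edges between $V(G)$ and $U$. Our first main result is the following.

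\begin{theor}\label{th:spectra}
There is a universal constant $C$ with the following property. For every large $n$ there is a border $H$ with at most $Cn/\sqrt{\ln n}$ vertices such that, with probability $1-o_n(1)$, the graph $G=G(n,1/2)$ satisfies
$$
G'*H\ \mbox{ is cospectral with }\ G*H\quad\Longrightarrow\quad G'\ \mbox{ is isomorphic to }\ G
$$
for all graphs $G'$. Moreover, the number of different spectra of graphs on $n$ vertices is at least
$$
2^{\,n^2/2-Cn^2/\sqrt{\ln n}}.
$$
Both assertions remain true if the adjacency matrix $A$ is replaced with the symmetric $\pm1$ matrix $J-2A$, where $J$ is the matrix of ones.
\end{theor}

The constant $1/2$ is optimal, since there are only $2^{\binom n2}$ graphs. We emphasize that Theorem~\ref{th:spectra} does not prove Conjecture~\ref{c:H}: it needs a border, and it compares $G*H$ only with graphs carrying the same border.

The second main result bounds the number of matrices with a prescribed Gram matrix. It allows the prescribed inner products to depend on the earlier rows, and its proof does not use \cite{X}.

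\begin{theor}\label{th:gram}
For every integer $K\geq1$ there is $C_K$ with the following property. Let $n\geq3$ and let $\mathcal M$ be a family of $n\times n$ matrices with integer entries in $[-K,K]$. Assume that, whenever two members of $\mathcal M$ have the same first $j-1$ rows, their $j$-th rows have the same inner product with each of those rows. Then
$$
|\mathcal M|\leq\exp\Big(C_K\,\frac{n^2\ln\ln n}{\ln n}\Big).
$$
\end{theor}

\begin{cor}\label{cor:gram}
Let $n\geq 3$ and $E_n:=\exp(Cn^2\ln\ln n/\ln n)$, where $C$ is a large universal constant.
\begin{itemize}
\item There are at most $E_n$ Hadamard matrices of order $n$, at most $E_n$ symmetric designs on $n$ points, and at most $E_n$ strongly regular graphs on $n$ vertices.
\item If $M_n$ is an $n\times n$ matrix with i.i.d.\ Bernoulli($p$) entries and $p\leq1/2$, then
$$
(1-p)^{n^2}\leq\max_{B}\,\Prob\big\{M_nM_n^\top=B\big\}\leq E_n\,(1-p)^{n^2}.
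$$
\end{itemize}
\end{cor}

Thus, for fixed $p$ and on the scale $e^{n^2}$, no value of the Gram matrix is more likely than the one produced by zero rows. Theorem~\ref{th:gram} is sharp up to the factor $\ln\ln n$; see Remark~\ref{r:gram}.

Section~\ref{s:over} describes the ideas of the proofs, and Section~\ref{s:prel} collects known facts. In Section~\ref{s:border} we construct a family of borders, and in Section~\ref{s:sep} we show that one of them separates almost all members of any given set of pairs of polynomials. Section~\ref{s:idle} contains the lattice estimate behind Theorem~\ref{th:gram}. The proofs are completed in Section~\ref{s:main}, and Section~\ref{s:open} lists some problems.

\section{Overview of the proofs}\label{s:over}

Both arguments exploit the same logarithmic surplus. An entry of a Bernoulli matrix carries one bit, whereas an inner product of two rows can carry about $\frac12\log_2n$ bits. This is the effect behind the coin weighing theorem of Erd\H os--R\'enyi \cite{ER}.

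\subsection{Packing two polynomials into one}

The generalized spectrum of $G$ is a pair of polynomials $(P,Q)$. The spectrum of $G*H$ amounts to the single function $P-\gamma_HQ$, where the rational function $\gamma_H$ depends only on the border. We want this map to be almost injective on a set $\F$ of at most $2^{n^2}$ pairs, about which we assume nothing else. A random choice of $H$ followed by a union bound cannot work, because there are only $2^{o(n^2)}$ borders with $o(n)$ vertices.

Instead, we use the border in two ways. First, we give $\gamma_H$ poles at $r$ points, so that $P-\gamma_HQ$ reveals the values of $Q$ there. If these points are sampled from a large set, then at most of the other points of the set the value of $Q$ is confined to a list of length $2^{O(n^2/r)}$. A second group of $r$ points does the same for another combination of $P$ and $Q$. Next, we vary a part of the border which does not affect this information, and which makes $\gamma_H$ take $n^{cr}$ different values at each of the remaining points. When $r\geq Cn/\sqrt{\ln n}$, there are many more such values than entries in the lists, and the union bound applies.

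The first step is a form of the {\it pinning lemma} of Montanari \cite{Mo} and Raghavendra--Tan \cite{RT}. Using one short random seed for many blocks of data is an idea from the theory of block sources \cite{CG,NZ}. To realize $n^{cr}$ values with only $O(r)$ vertices we use continued fractions, Paley's conference matrices \cite{Pa}, and a variant of the $2$-lift of a signed graph \cite{BL}.

\subsection{A potential for the orthogonal lattice}

For Theorem~\ref{th:gram} we expose the rows one at a time. The candidates for the next row lie in a coset of the lattice $L$ of integer vectors orthogonal to the previous rows. We attach to $L$ a potential which measures its densest sublattice and is at most $4n\ln\ln n$. Only $O(n\ln\ln n/\ln n)$ rows can decrease the potential by $\frac13\ln n$. We call the other rows {\it idle}, and show that there are few idle candidates. Indeed, the projection of such a vector onto the dense sublattice is a combination of a few short dual vectors, while the complementary projection lies in a sparse lattice.

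Densest sublattices come from the canonical filtration of Stuhler \cite{St} and Grayson \cite{Gr}. Both projections are counted with the reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite{RS}, who also use that filtration.

\section{Preliminaries}\label{s:prel}

\subsection{General notation}

We assume throughout that $n$ is sufficiently large. We write $[m]=\{1,\dots,m\}$, $\one=(1,\dots,1)$ and $J=\one\one^\top$, with dimensions clear from the context. The Euclidean norm is $\|\cdot\|$, and $t-A$ stands for $tI-A$. The adjacency matrix of a graph $G$ is $A_G$. For $y\in\R$, the {\it $y$-spectrum} of $G$ is the spectrum of $A_G+yJ$. The two cases of Theorem~\ref{th:spectra} are $y=0$ and $y=-1/2$.

\subsection{Green functions}

A {\it Green function} is a finite sum $\sum_ic_i/(t-\mu_i)$ with real $\mu_i$ and positive $c_i$. If $S$ is a real symmetric $k\times k$ matrix and $u\in\R^k$, then $u^\top(t-S)^{-1}u$ is a Green function with at most $k$ poles. Since the residues are positive, a sum of Green functions has a pole wherever one of the summands does.

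For a graph $G$ on $n$ vertices set
$$
P_G(t):=\det(t-A_G),\qquad Q_G(t):=\one^\top\operatorname{adj}(t-A_G)\one .
$$
Then $\det(t-A_G-zJ)=P_G-zQ_G$ for every $z$. In particular, the complement of $G$ has characteristic polynomial $(-1)^n(P_G+Q_G)(-t-1)$. Hence the generalized spectrum and the pair $(P_G,Q_G)$ determine each other.

Fix $y$. For a border $H$ with distinguished set $U$, let $\one_U$ be the indicator vector of $U$ and set
$$
\gamma_H(t):=u^\top(t-A_H-yJ)^{-1}u,\qquad\mbox{where }\ u:=\one_U+y\one .
$$
The off-diagonal block of $A_{G*H}+yJ$ is $\one u^\top$, so the Schur complement formula gives
\begin{equation}\label{eq:schur}
\det(t-A_{G*H}-yJ)=\det(t-A_H-yJ)\,\big(P_G-(y+\gamma_H)Q_G\big).
\end{equation}

\subsection{Lattices}

Lattices in $\R^n$ may have any rank. By $\det L$ we denote the covolume of $L$ in its linear span, with $\det\{0\}=1$, and by $L^*$ the dual lattice in that span. A sublattice $D\subset L$ is {\it primitive} if $D=L\cap\operatorname{span}D$. We use the following standard facts.
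\begin{itemize}
\item[(L1)] If $D,D'\subset\Z^n$, then $\det(D+D')\det(D\cap D')\leq\det D\,\det D'$ and $\rank(D+D')+\rank(D\cap D')=\rank D+\rank D'$.
\item[(L2)] If $D$ is primitive in $L$, then the orthogonal projection of $L$ onto $D^\perp$ is a lattice of rank $\rank L-\rank D$ and determinant $\det L/\det D$.
\item[(L3)] The map $D_0\mapsto D^*\cap D_0^\perp$ is a bijection between the primitive sublattices of $D$ and those of $D^*$. The image of $D_0$ has rank $\rank D-\rank D_0$ and determinant $\det D_0/\det D$.
\item[(L4)] (Minkowski's second theorem.) A lattice $L$ of rank $\ell\geq 1$ contains linearly independent vectors $z_1,\dots,z_\ell$ with $\prod_i\|z_i\|\leq\ell^{\ell/2}\det L$.
\end{itemize}

\begin{theor*}[Reverse Minkowski theorem, \cite{RS}]
There is a universal constant $C_0$ with the following property. Let $n\geq2$ and let $L\subset\R^n$ be a lattice all of whose sublattices have determinant at least $1$. Then $\sum_{z\in L}\exp(-C_0\|z\|^2\ln^2n)\leq3/2$.
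\end{theor*}

By the Poisson summation formula, the sum over a translate of $L$ does not exceed the sum over $L$. Therefore, for such a lattice, any $x\in\R^n$ and any $R>0$,
\begin{equation}\label{eq:RM}
\big|\{z\in L:\ \|z-x\|\leq R\}\big|\leq2\exp(C_0R^2\ln^2n).
\end{equation}

\section{Construction of borders}\label{s:border}

The following parameters are used in this section and the next one. Set
$$
r:=\big\lceil15n/\sqrt{\ln n}\,\big\rceil,\qquad W:=\lfloor n^{1/4}\rfloor .
$$
Let $\W$ be the set of odd primes not exceeding $W$, and fix a prime $w_0\in[3W,6W]$. Let $\Omega:=\W^5$. Since $|\W|\geq n^{2/9}$, we have
\begin{equation}\label{eq:Omega}
6n<|\Omega|\leq n^{5/4}.
\end{equation}

\subsection{Weights and signs}

A {\it weighted graph} is a graph $T$ on $[N]$ whose vertices carry weights $w(i)\in\W\cup\{0,w_0\}$. Its {\it resolvent} is
$$
R_T(t):=\big(t-A_T-t^{-1}\diag(w(i))\big)^{-1}.
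$$
The first lemma shows that a weight costs, on average, about one additional vertex.

\begin{lemma}\label{l:weights}
Let $T$ be a weighted graph on $[N]$ and let $m\geq2N+2\sqrt n$ be an integer. There is a symmetric $m\times m$ matrix $S$ with entries in $\{0,\pm1\}$ and zero diagonal such that $R_T(t)$ is the upper left $N\times N$ block of $(t-S)^{-1}$.
\end{lemma}

\begin{proof}
For every odd prime $w$, Paley \cite{Pa} constructed a square matrix of order $w+1$ with entries in $\{0,\pm1\}$ whose rows are orthogonal and have squared norm $w$. Suppose that $N_w$ vertices have weight $w$. A direct sum of copies of this matrix provides $N_w$ orthogonal rows of squared norm $w$ in at most $N_w+w$ columns. We use disjoint sets of columns for different primes, and zero rows for the weight $0$. In total we need at most $N+W^2+6W\leq m-N$ columns. Adding zero columns, we get an $N\times(m-N)$ matrix $Z$ with $ZZ^\top=\diag(w(i))$. By the Schur complement formula,
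$$
S:=\begin{pmatrix}A_T&Z\\Z^\top&0\end{pmatrix}
$$
has the required property.
\end{proof}

In particular, the diagonal entries of $R_T$ are Green functions. The next lemma removes the signs.

\begin{lemma}\label{l:lift}
Let $y\in\R$, $v\in\{0,1\}^m$ and $k\geq4m$. There is a Green function $\gamma_0$ with at most $k$ poles with the following property. For every symmetric $m\times m$ matrix $S$ with entries in $\{0,\pm1\}$ and zero diagonal there is a border $H$ on $k$ vertices such that
$$
2\gamma_H(2t)=\gamma_0(t)+v^\top(t-S)^{-1}v .
$$
\end{lemma}

\begin{proof}
The vertices of $H$ are the triples $(i,\varepsilon,a)\in[m]\times\{\pm1\}\times\{1,2\}$ and $k-4m$ isolated vertices. For $i\neq j$, we join $(i,\varepsilon,a)$ to $(j,\delta,b)$ if either $S_{ij}=\varepsilon\delta$, or $S_{ij}=0$ and $a=b$. Let $U$ consist of the triples with $v_i=1$ and $\varepsilon=1$.

Call a function on $V(H)$ {\it even} if its value at $(i,\varepsilon,a)$ depends only on $i$. Call it {\it odd} if it vanishes at the isolated vertices and equals $\varepsilon z_i$ at $(i,\varepsilon,a)$ for some $z\in\R^m$. These two subspaces are orthogonal.

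For each $j\neq i$, the vertex $(i,\varepsilon,a)$ has exactly two neighbors with first coordinate $j$. Hence the even subspace is invariant under $A_H+yJ$, and the action on it does not depend on $S$. The odd subspace is annihilated by $J$, and $A_H$ acts on it by $z\mapsto2Sz$.

The vector $u=\one_U+y\one$ is the sum of an even function, which does not depend on $S$, and of the odd function given by $z=v/2$. The inner product of two odd functions is four times that of the corresponding vectors $z$. Therefore
$$
\gamma_H(t)=\gamma_{\rm even}(t)+v^\top(t-2S)^{-1}v,
$$
where $\gamma_{\rm even}$ is a Green function with at most $k$ poles which does not depend on $S$. Take $\gamma_0(t):=2\gamma_{\rm even}(2t)$.
\end{proof}

\subsection{Continued fractions}

For a finite sequence of weights $\w=(w_1,\dots,w_\ell)$, write $\w'=(w_2,\dots,w_\ell)$ and define recursively
$$
g_\emptyset(t):=0,\qquad g_\w(t):=\frac1{t-w_1/t-g_{\w'}(t)}.
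$$
By the Schur complement formula, $g_\w$ is the diagonal entry, at the first vertex, of the resolvent of the path with weights $\w$. So it is a Green function.

\begin{lemma}\label{l:cf}
Let $t\geq\sqrt{3W}$ and $\ell\geq1$. Then $1<tg_\w(t)\leq2$ for all $\w\in\W^\ell$, and the map $\w\mapsto g_\w(t)$ is injective on $\W^\ell$.
\end{lemma}

\begin{proof}
We use induction on $\ell$ and the identity
$$
tg_\w(t)=\frac{t^2}{t^2-(w_1+tg_{\w'}(t))}.
$$
Here $0<w_1+tg_{\w'}(t)\leq W+2\leq t^2/2$, which gives the inequalities. The identity also shows that $g_\w(t)$ determines $w_1+tg_{\w'}(t)$. The number $w_1$ is an integer, while $tg_{\w'}(t)$ is zero for $\ell=1$ and lies in $(1,2]$ for $\ell>1$. Hence both summands are determined, and then so is $\w'$.
\end{proof}

\begin{lemma}\label{l:poles}
There are distinct numbers $\lambda_\omega\geq\sqrt{3W}$, $\omega\in\Omega$, such that $g_{(w_0,\omega)}$ has a pole at $\lambda_\omega$.
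\end{lemma}

\begin{proof}
We have $g_{(w_0,\omega)}(t)=t/(t^2-w_0-tg_\omega(t))$. By Lemma~\ref{l:cf}, the denominator is continuous on $[\sqrt{w_0+1},\sqrt{w_0+2}]$, negative at the left endpoint and non-negative at the right one. Let $\lambda_\omega$ be one of its zeros in this interval. If $\lambda_\omega=\lambda_{\omega'}=\lambda$, then $g_\omega(\lambda)=g_{\omega'}(\lambda)$, so $\omega=\omega'$ by Lemma~\ref{l:cf}.
\end{proof}

For $\alpha,\beta\in\Omega^r$ and $\s\in\W^r$ define
$$
\sigma_\alpha:=\sum_{i=1}^rg_{(w_0,\alpha_i)}\qquad\mbox{and}\qquad
h_{\beta,\s}:=\frac1{t-\sigma_\beta-g_\s}.
$$
We refer to $\s$ as the {\it seed}.

\begin{prop}\label{p:border}
The functions $\sigma_\alpha$ and $h_{\beta,\s}$ are Green functions. Further, let $y\in\R$ and $108r\leq k\leq n$. There is a Green function $\gamma_0$ with at most $n$ poles such that for all $\alpha,\beta\in\Omega^r$ and $\s\in\W^r$ some border $H$ on $k$ vertices satisfies
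$$
2\gamma_H(2t)=\gamma_0(t)+\sigma_\alpha(t)+h_{\beta,\s}(t).
$$
\end{prop}

\begin{proof}
Consider the following weighted forest $T$ with $r+1$ rooted components. For $i\leq r$, the $i$-th component is the path with weights $(w_0,\alpha_i)$, rooted at its first vertex. The last component has a root of weight $0$, which is joined to the first vertices of $r+1$ disjoint paths with weights $(w_0,\beta_1),\dots,(w_0,\beta_r)$ and $\s$. The diagonal entries of $R_T$ at the roots are $g_{(w_0,\alpha_i)}$ and, by the Schur complement formula, $h_{\beta,\s}$. This proves the first assertion.

The forest has $13r+1$ vertices, so Lemma~\ref{l:weights} applies with $m=27r$. Number the roots first, and let $v\in\{0,1\}^m$ be the indicator of $[r+1]$. Since the roots lie in different components, $v^\top(t-S)^{-1}v=\sigma_\alpha+h_{\beta,\s}$. The vector $v$ does not depend on $\alpha,\beta,\s$, and it remains to apply Lemma~\ref{l:lift}.
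\end{proof}

\section{Separating pairs of polynomials}\label{s:sep}

The goal of this section is to prove the following statement.

\begin{prop}\label{p:sep}
Let $\F$ be a set of at most $2^{n^2}$ pairs $(P,Q)$ of real polynomials of degree at most $n$, and let $\gamma_0$ be a Green function with at most $n$ poles. Then there are $\alpha,\beta\in\Omega^r$ and $\s\in\W^r$ such that all but at most $6e^{-r/64}|\F|$ elements of $\F$ are alone in their fibers under the map
$$
(P,Q)\longmapsto P-(\gamma_0+\sigma_\alpha+h_{\beta,\s})\,Q,\qquad (P,Q)\in\F.
$$
\end{prop}

We start with the pinning lemma.

\begin{lemma}\label{l:pin}
Let $|\F|\leq2^{n^2}$, and for each $X\in\F$ let $f_X:\Omega\to\R$ be a function. There are $\omega_1,\dots,\omega_r\in\Omega$ and sets $\LL_X(\omega)\subset\R$, for $X\in\F$ and $\omega\in\Omega$, with the following properties.
\begin{itemize}
\item Each set $\LL_X(\omega)$ has at most $r\,2^{16n^2/r}$ elements.
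\item If $f_X(\omega_i)=f_{X'}(\omega_i)$ for all $i\leq r$, then $\LL_X(\omega)=\LL_{X'}(\omega)$ for all $\omega$.
\item For all but at most $e^{-r/64}|\F|$ elements $X$, we have $f_X(\omega)\in\LL_X(\omega)$ for at least $\frac78|\Omega|$ points $\omega$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $\omega_1,\dots,\omega_r$ independently and uniformly, and set $\theta:=16n^2/r$. Fix $X$. For $0\leq j\leq r$, let $\F_j$ be the set of all $X'\in\F$ such that $f_{X'}$ and $f_X$ agree at $\omega_1,\dots,\omega_j$. Call a number $z$ {\it $j$-popular at $\omega$} if $f_{X'}(\omega)=z$ for at least $2^{-\theta}|\F_j|$ elements $X'\in\F_j$. Let $\LL_X(\omega)$ consist of the numbers that are $j$-popular at $\omega$ for some $j<r$. The first two properties hold by construction.

Let $\xi_j$ be the indicator of the event that $f_X(\omega_{j+1})$ is not $j$-popular at $\omega_{j+1}$, and let $q_j$ be the probability of this event given $\omega_1,\dots,\omega_j$. If $\xi_j=1$, then $|\F_{j+1}|<2^{-\theta}|\F_j|$. Since $X\in\F_r$, we always have $\sum_{j<r}\xi_j\leq n^2/\theta=r/16$. The variable
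$$
\Pi:=\prod_{j=0}^{r-1}\frac{2^{-\xi_j}}{1-q_j/2}
$$
has expectation $1$, because each factor has conditional expectation $1$.

Suppose that $f_X(\omega)\notin\LL_X(\omega)$ for more than $|\Omega|/8$ points. Then $q_j>1/8$ for every $j<r$, and so $\Pi\geq(e/2)^{r/16}\geq e^{r/64}$. By Markov's inequality, this happens with probability at most $e^{-r/64}$. Averaging over $X$, we find $\omega_1,\dots,\omega_r$ with the third property.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:sep}]
We write $X=(P_X,Q_X)$ for the elements of $\F$.

\smallskip\noindent
{\it Step 1. The choice of $\alpha$ and $\beta$.}
Apply Lemma~\ref{l:pin} with $f_X(\omega):=Q_X(\lambda_\omega)$. Let $\alpha\in\Omega^r$ be the resulting sequence and let $\LL_X$ be the resulting lists. Write $\gamma_0+\sigma_\alpha=b/a$ in lowest terms. Each $g_{(w_0,\omega)}$ is a rational function of degree at most $12$, so $\deg b<\deg a\leq n+12r\leq2n$. Set
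$$
Y_X:=aP_X-bQ_X,
$$
which is a polynomial of degree at most $3n$. Apply Lemma~\ref{l:pin} again, with $f_X(\omega):=Y_X(\lambda_\omega)$, to obtain $\beta\in\Omega^r$ and lists $\LL'_X$.

Call $X$ {\it good} if it is not exceptional in either application. At most $2e^{-r/64}|\F|$ elements are not good. None of these objects depends on the seed.

\smallskip\noindent
{\it Step 2. Few seeds produce a collision.}
Fix a good $X$. Suppose that for a seed $\s$ some good $X'\neq X$ has the same image as $X$. Let $\Delta P$, $\Delta Q$, $\Delta Y$ be the differences of the corresponding polynomials. Then
\begin{equation}\label{eq:col1}
\Delta P=(\gamma_0+\sigma_\alpha+h_{\beta,\s})\,\Delta Q .
\end{equation}
In particular, $\Delta Q\neq0$. The sum in parentheses has a pole at each $\lambda_{\alpha_i}$, so $\Delta Q$ vanishes at these points. Hence $\LL_{X'}=\LL_X$.

Next, \eqref{eq:col1} gives $\Delta Y=a\,h_{\beta,\s}\,\Delta Q\neq0$, that is,
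\begin{equation}\label{eq:col2}
(t-\sigma_\beta-g_\s)\,\Delta Y=a\,\Delta Q .
\end{equation}
The right-hand side is a polynomial, so $\Delta Y$ vanishes at every pole of $\sigma_\beta$, and in particular at each $\lambda_{\beta_i}$. Hence $\LL'_{X'}=\LL'_X$.

Since $X'$ is good, it follows from \eqref{eq:Omega} that there are more than $3n$ points $\omega$ with
$$
Q_{X'}(\lambda_\omega)\in\LL_X(\omega)\qquad\mbox{and}\qquad Y_{X'}(\lambda_\omega)\in\LL'_X(\omega).
$$
The numbers $\lambda_\omega$ are distinct and $\deg\Delta Y\leq3n$, so one of these points satisfies $\Delta Y(\lambda_\omega)\neq0$. Then $\lambda:=\lambda_\omega$ is not a pole of $\sigma_\beta$, and \eqref{eq:col2} yields
$$
g_\s(\lambda)=\lambda-\sigma_\beta(\lambda)-a(\lambda)\,\frac{Q_X(\lambda)-Q_{X'}(\lambda)}{Y_X(\lambda)-Y_{X'}(\lambda)}.
$$
By Lemma~\ref{l:cf}, the left-hand side determines $\s$. Thus, for the fixed $X$, the seed is determined by $\omega$, one element of $\LL_X(\omega)$ and one element of $\LL'_X(\omega)$. Since $n^2/r\leq r\ln n/225$, the number of such seeds is at most
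$$
|\Omega|\,r^2\,2^{32n^2/r}\leq n^{5/4}r^2\,n^{r/10}\leq e^{-r}n^{2r/9}\leq e^{-r}|\W|^r .
$$

\smallskip\noindent
{\it Step 3. The choice of the seed.}
By Step~2 and averaging, there is a seed for which at most $e^{-r}|\F|$ good elements share their image with another good element. Let $\F'$ be the set of the remaining good elements. Then $|\F\setminus\F'|\leq3e^{-r/64}|\F|$ and the map is injective on $\F'$. Hence each element of $\F\setminus\F'$ shares its image with at most one element of $\F'$. Therefore at most $2|\F\setminus\F'|$ elements fail to be alone in their fibers.
\end{proof}

\begin{rem}\label{r:border}
For arbitrary sets $\F$ the order $n/\sqrt{\ln n}$ of the border cannot be improved. Let $y=0$, and let $\F$ consist of the $k^{32k^2}$ pairs of polynomials $\sum_{i<2k}c_it^i$ with integer $c_i\in[1,k^{8k}]$. If $H$ has at most $k$ vertices, then $\gamma_H=b/a$, where $a$ and $b$ are integer polynomials of degree at most $k$ whose coefficients have absolute sum at most $(k+1)^k\leq k^{2k}$. So $aP-bQ$ takes at most $(5k^{10k})^{3k}=o(|\F|)$ values. On the other hand, $|\F|\leq2^{n^2}$ when $k\leq cn/\sqrt{\ln n}$ for a small constant $c>0$.
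\end{rem}

\section{Idle vectors}\label{s:idle}

In this section $K\geq1$ is fixed, $n$ is large in terms of $K$, and $s:=\ln^2n$. For a sublattice $D\subset\Z^n$ and $\tau\geq1$ set
$$
\psi_\tau(D):=\rank D\cdot\ln\tau-\ln\det D .
$$
Since $(\det D)^2$ is a positive integer, $\psi_\tau$ attains its maximum over the sublattices of any $L\subset\Z^n$. A maximizer is primitive in $L$, as otherwise we could decrease its determinant without changing its rank. Define the {\it potential}
$$
\Psi(L):=\max_{D\subset L}\psi_{s^2}(D).
$$
It is monotone under inclusion, and
\begin{equation}\label{eq:pot}
0\leq\Psi(L)\leq2n\ln s=4n\ln\ln n .
\end{equation}
We say that $x\in\Z^n$ is {\it idle} for $L$ if $\Psi(L\cap x^\perp)\geq\Psi(L)-\frac13\ln n$.

\begin{prop}\label{p:idle}
Let $L\subset\Z^n$ be a sublattice and let $x_0\in\Z^n$. Then the coset $x_0+L$ contains at most $\exp(n/\ln n)$ vectors which are idle for $L$ and have norm at most $K\sqrt n$.
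\end{prop}

\begin{proof}
Fix a sublattice $D\subset L$ maximizing $\psi_s$. Note that the parameter here is $s$, while the potential uses $s^2$. Let $\pi$ and $\pi^\perp$ be the orthogonal projections onto the span of $D$ and onto $D^\perp$. For vectors $x$ as in the statement, we count the possible values of $\pi^\perp x$ and of $\pi x$ separately.

\smallskip\noindent
{\it Step 1. The component $\pi^\perp x$.}
Every sublattice of $\pi^\perp L$ has the form $\pi^\perp D_1$ with $D\subset D_1\subset L$. If it has rank $\ell$, then by (L2) and the inequality $\psi_s(D_1)\leq\psi_s(D)$ its determinant is $\det D_1/\det D\geq s^\ell$. Thus \eqref{eq:RM} applies to the lattice $s^{-1}\pi^\perp L$. The vector $\pi^\perp x$ lies in a fixed translate of $\pi^\perp L$ and has norm at most $K\sqrt n$. So it takes at most
\begin{equation}\label{eq:count1}
2\exp\big(C_0K^2n\ln^2n/s^2\big)=2\exp\big(C_0K^2n/\ln^2n\big)
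\end{equation}
values.

\smallskip\noindent
{\it Step 2. The dual of $D$.}
By (L3), a primitive sublattice of $D^*$ of rank $\ell$ has determinant $\det D_0/\det D$ for some $D_0\subset D$ of corank $\ell$. Since $\psi_s(D_0)\leq\psi_s(D)$, this determinant is at least $s^{-\ell}$. Hence
\begin{equation}\label{eq:dual}
\mbox{all sublattices of $sD^*$ have determinant at least $1$.}
\end{equation}

\smallskip\noindent
{\it Step 3. The component $\pi x$ is spanned by a few short vectors.}
Let $x$ be idle, and let $D'\subset L\cap x^\perp$ attain $\Psi(L\cap x^\perp)$. The lattice $D'$ is primitive in $L\cap x^\perp$, hence in $L$, and so $D\cap D'$ is primitive in $D$. By (L1),
\begin{equation}\label{eq:sub}
\psi_{s^2}(D)-\psi_{s^2}(D\cap D')\leq\psi_{s^2}(D+D')-\psi_{s^2}(D')\leq\Psi(L)-\Psi(L\cap x^\perp)\leq\tfrac13\ln n .
\end{equation}
Let $N:=D^*\cap(D\cap D')^\perp$ and $\ell:=\rank N$. The vector $x$ has integer inner products with $D$ and is orthogonal to $D'$, so $\pi x\in N$. By (L3), the left-hand side of \eqref{eq:sub} equals $2\ell\ln s+\ln\det N$. Therefore
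$$
s^\ell\det(sN)\leq n^{1/3}.
$$
By \eqref{eq:dual} we have $\det(sN)\geq1$, and hence $\ell\leq\ln n\leq s$. If $\ell\geq 1$, then (L4) provides linearly independent $z_1,\dots,z_\ell\in sN$ with
$$
\prod_{i=1}^\ell\|z_i\|\leq\ell^{\ell/2}\det(sN)\leq n^{1/3}.
$$
By \eqref{eq:dual} and Hadamard's inequality, the product of any $\ell-1$ of these norms is at least $1$. Thus $\|z_i\|\leq n^{1/3}$ for every $i$.

\smallskip\noindent
{\it Step 4. Counting.}
The lattice $N$ is primitive in $D^*$, so it is determined by the vectors $z_i\in sD^*$. We pad this list with zero vectors to the length $\lfloor\ln n\rfloor$. By \eqref{eq:dual} and \eqref{eq:RM}, there are at most
\begin{equation}\label{eq:count2}
\big(2\exp(C_0n^{2/3}\ln^2n)\big)^{\ln n}
\end{equation}
possibilities for $N$. By \eqref{eq:dual} again, distinct points of $N$ are at distance at least $1/s$. Since $\|\pi x\|\leq K\sqrt n$, a comparison of volumes shows that, given $N$, the vector $\pi x$ takes at most
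\begin{equation}\label{eq:count3}
(1+2sK\sqrt n)^{\ln n}
\end{equation}
values. The product of \eqref{eq:count1}, \eqref{eq:count2} and \eqref{eq:count3} is at most $\exp(n/\ln n)$ for large $n$.
\end{proof}

\section{Proof of the main theorems}\label{s:main}

\begin{proof}[Proof of Theorem~\ref{th:spectra}]
Fix $y\in\{0,-1/2\}$ and any integer $k$ with $108r\leq k\leq n$. Let $\gamma_0$ be given by Proposition~\ref{p:border}. To a graph $G$ on $n$ vertices assign the pair
$$
X_G:=\big(2(P_G-yQ_G)(2t),\ Q_G(2t)\big),
$$
which is equivalent to its generalized spectrum. Let $\F$ be the set of all such pairs. Take $\alpha,\beta,\s$ from Proposition~\ref{p:sep}, and let $H$ be the corresponding border on $k$ vertices from Proposition~\ref{p:border}.

The image of $X_G$ under the map in Proposition~\ref{p:sep} is $2\big(P_G-(y+\gamma_H)Q_G\big)(2t)$. By \eqref{eq:schur}, the graphs $G*H$ and $G'*H$ have the same $y$-spectrum if and only if $G'$ has $n$ vertices and $X_G$, $X_{G'}$ have the same image. So the required implication holds for $G$ as soon as $G$ is determined by its generalized spectrum and $X_G$ is alone in its fiber.

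By Xiang's theorem, the first condition fails with probability $o_n(1)$. Let $u_n$ be the number of isomorphism classes of graphs on $n$ vertices. It is classical that $u_n=(1+o_n(1))2^{\binom n2}/n!$ (see \cite{HP}), and clearly $|\F|\leq u_n$. The graphs that satisfy the first condition but not the second form at most $6e^{-r/64}u_n$ isomorphism classes. Each class has probability at most $n!\,2^{-\binom n2}$, so their total probability is $o_n(1)$. Taking $k=108r$ proves the first assertion.

It follows that for every $k\in[108r,n]$ graphs on $n+k$ vertices have at least $2^{\binom n2-1}/n!$ different $y$-spectra. Given a large integer $\nu$, take $k:=\lceil2000\nu/\sqrt{\ln\nu}\,\rceil$ and $n:=\nu-k$. Then $108r\leq k\leq n$, and
$$
2^{\binom n2-1}/n!\geq2^{\,\nu^2/2-C\nu^2/\sqrt{\ln\nu}}
$$
for a universal constant $C$. This proves the second assertion. Finally, $J-2A=-2(A-J/2)$, so the case $y=-1/2$ gives the statement about $\pm1$ matrices.
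\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:gram}]
By adjusting $C_K$ we may assume that $n$ is large. For a matrix in $\mathcal M$ with rows $x_1,\dots,x_n$, set
$$
L_j:=\Z^n\cap x_1^\perp\cap\dots\cap x_{j-1}^\perp,\qquad j\leq n+1,
$$
and let $I$ be the set of indices $j\leq n$ such that $x_j$ is not idle for $L_j$. The sequence $\Psi(L_j)$ is non-increasing, and it decreases by more than $\frac13\ln n$ after each $j\in I$. By \eqref{eq:pot},
$$
|I|\leq12n\ln\ln n/\ln n .
$$
There are at most $2^n$ choices of $I$. Given $I$, we choose the rows in order. For $j\in I$ there are at most $(2K+1)^n$ choices of $x_j$. Now let $j\notin I$. By the assumption on $\mathcal M$, all possible $j$-th rows following $x_1,\dots,x_{j-1}$ lie in one coset of $L_j$. So Proposition~\ref{p:idle} leaves at most $\exp(n/\ln n)$ choices. Altogether,
$$
|\mathcal M|\leq2^n\,(2K+1)^{12n^2\ln\ln n/\ln n}\exp(n^2/\ln n),
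$$
and the result follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gram}]
For every $B$, the family of all $\{0,\pm1\}$ matrices $M$ with $MM^\top=B$ satisfies the assumption of Theorem~\ref{th:gram} with $K=1$. This covers Hadamard matrices and incidence matrices of symmetric designs with given parameters.

In a strongly regular graph, two vertices have $\lambda$ common neighbors if they are adjacent and $\mu$ common neighbors otherwise. Hence, given $\lambda$ and $\mu$, the inner product of the rows $i<j$ of the adjacency matrix is determined by the row $i$, and Theorem~\ref{th:gram} applies again. For both designs and graphs there are at most $(n+1)^2$ choices of the parameters.

Finally, for $p\leq1/2$ every $0/1$ matrix has probability at most $(1-p)^{n^2}$, with equality for the zero matrix. This gives the second assertion.
\end{proof}

\begin{rem}\label{r:gram}
Let $k:=\lfloor n/\log_2(n+1)\rfloor$. There are $2^{kn}$ matrices with $0/1$ entries whose last $n-k$ rows vanish, and they have at most $(n+1)^{k(k+1)/2}\leq2^{(k+1)n/2}$ different Gram matrices. So some Gram matrix is shared by at least $2^{(k-1)n/2}\geq\exp(cn^2/\ln n)$ of them, where $c>0$ is a universal constant.
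\end{rem}

\section{Open questions}\label{s:open}

By Remark~\ref{r:border}, a substantially smaller border in Theorem~\ref{th:spectra} would require some information about generalized spectra beyond their number. Removing the border altogether is Conjecture~\ref{c:H}. The following problem is a natural intermediate step.

\begin{Problem}[Entropy of the spectrum]
Show that, with probability $1-o_n(1)$, the graph $G(n,1/2)$ is cospectral with at most $2^{o(n^2)}$ graphs.
\end{Problem}

Formula \eqref{eq:schur} and Proposition~\ref{p:sep} do not use the symmetry of $A_G$. Therefore a positive answer to the next problem would show that $0/1$ matrices of order $n$ have $2^{(1-o_n(1))n^2}$ characteristic polynomials.

\begin{Problem}[Non-symmetric matrices]
Show that the pair of characteristic polynomials of $M$ and $J-M$ takes $2^{(1-o_n(1))n^2}$ values as $M$ ranges over the $n\times n$ matrices with $0/1$ entries.
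\end{Problem}

By Remark~\ref{r:gram}, no bound valid for all Gram matrices can go below $\exp(cn^2/\ln n)$. Further progress on the conjecture of \cite{FJZ} thus has to use more than the assumption of Theorem~\ref{th:gram}.

\begin{Problem}[Hadamard matrices]
Show that for some $c>0$ and all large $n$ there are at most $\exp(n^{2-c})$ Hadamard matrices of order $n$.
\end{Problem}

\end{document}
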